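\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Lv}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.3em}
\title[Carath\'eodory incompleteness on domains of finite type]{Carath\'eodory incompleteness\\of pseudoconvex domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\raggedbottom
\begin{abstract}
For every $n\ge4$ we construct a bounded pseudoconvex domain in $\C^n$ with smooth real-analytic boundary that is not complete in the Carath\'eodory distance. It contains a transversal disc on which all holomorphic functions bounded by one obey a common H\"older estimate up to the boundary. The order of regularity grows linearly with $n$, so in high dimensions the Carath\'eodory metric even stays bounded in the normal direction. None of these domains can be mapped properly into a bounded convex domain. We also give an incomplete smoothly bounded pseudoconvex domain in $\C^2$. The real-analytic examples arise by inserting a monomial that is missing on a singular curve into the defining function, with a polynomial in the role of a cutoff.
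\end{abstract}
\maketitle

\section{Introduction}
The Carath\'eodory distance measures how well bounded holomorphic functions separate points. On a bounded domain $\Omega\subset\C^n$, this distance $c_\Omega$ and its infinitesimal form $\gamma_\Omega$ are given by
\begin{equation}\label{eq:car}
\tanh c_\Omega(a,b)=\sup_F|F(b)|,\qquad \gamma_\Omega(a;V)=\sup_F|dF_a(V)|,
\end{equation}
where $F$ ranges over the holomorphic maps from $\Omega$ to the unit disc $\D$ with $F(a)=0$. The domain is \emph{Carath\'eodory complete} if every $c_\Omega$-Cauchy sequence converges to a point of $\Omega$. Which smoothly bounded pseudoconvex domains are complete is an old problem; see \cite{JP} for its background. We ask whether finite D'Angelo type, or even a real-analytic boundary, is enough.

Bounded convex domains are complete, and so is every bounded domain that has a holomorphic peak function at each boundary point~\cite{JP}. The latter criterion applies to strongly pseudoconvex domains. It applies to pseudoconvex domains of finite type in $\C^2$ by the work of Bedford--Forn\ae ss~\cite{BF} and Forn\ae ss--McNeal~\cite{FM}, and to $h$-extendible domains by the work of Yu~\cite{Yu94} and Diederich--Herbort~\cite{DH}. Graham~\cite{Graham} and Catlin~\cite{Catlin} determined the size of $\gamma_\Omega$ on strongly pseudoconvex domains and on finite-type domains in $\C^2$, respectively. In both cases it grows like the reciprocal of the boundary distance in the normal direction.

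Obstructions of several kinds are known. Kohn--Nirenberg~\cite{KN} found a finite-type point with no holomorphic support function, and Yu~\cite{Yu97} found a $B$-regular boundary point with no peak function. Neither phenomenon forces incompleteness: a convex domain with a disc in its boundary has non-peak points and is complete. Sibony~\cite{Sibony86} showed that the embedding of strongly pseudoconvex domains into convex domains, due to Forn\ae ss~\cite{Fornaess}, does not extend to all smoothly bounded pseudoconvex domains.

The closest earlier work is that of Edigarian. In \cite{EdComplete} he proves Kobayashi completeness under the finite-type hypothesis and gives a smooth counterexample without it. That example is also Carath\'eodory incomplete, because the Kobayashi distance dominates $c_\Omega$. In \cite{EdMetrics} he shows that the invariant metrics need not be comparable on a real-analytic pseudoconvex domain in $\C^3$. These results do not decide Carath\'eodory completeness in finite type.

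All our examples are Hartogs domains
\begin{equation}\label{eq:domain}
\Omega_P\coloneqq\{(Z,w)\in\C^{n-1}\times\C:|w|^2+P(Z)<1\},\qquad P(0)=0.
\end{equation}
The line $Z=0$ meets $\Omega_P$ in the disc $\{0\}\times\D$ and crosses the boundary transversally along the circle $\{0\}\times\partial\D$. We write $\|F\|_\infty$ for the norm of $H^\infty(\Omega_P)$. For nonintegral $\beta>0$, the space $C^\beta(\overline\D)$ consists of the functions whose derivatives of order $\lfloor\beta\rfloor$ are H\"older continuous with exponent $\beta-\lfloor\beta\rfloor$.

\begin{theorem}\label{thm:main}
Let $n\ge4$ and $\alpha_n\coloneqq\lfloor(n-1)/3\rfloor/72300$. There is a real polynomial $P$ on $\C^{n-1}$ with $P(0)=0$ for which $\Omega\coloneqq\Omega_P$ satisfies the following.
\begin{enumerate}
\item It is a bounded pseudoconvex domain with smooth real-analytic boundary, and hence of finite type. It is strongly pseudoconvex off the circle $\{0\}\times\partial\D$.
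\item For every nonintegral $\beta\in(0,\alpha_n)$ there is a constant $C$ such that
\begin{equation}\label{eq:holder}
\|F(0,\cdot)\|_{C^\beta(\overline\D)}\le C\|F\|_\infty\qquad(F\in H^\infty(\Omega)).
\end{equation}
\item It is not Carath\'eodory complete, and the radius $\{0\}\times[0,1)$ has finite $\gamma_\Omega$-length. There is no proper holomorphic map from $\Omega$ into a bounded convex domain of any dimension. If $\alpha_n>1$, then $\gamma_\Omega((0,w);\partial/\partial w)$ is bounded for $w\in\D$.
\end{enumerate}
\end{theorem}

We have not tried to optimize $\alpha_n$. In $\C^2$ finite type implies completeness, but smoothness does not. We know of no earlier example in this dimension.

\begin{theorem}\label{thm:two}
There is a real function $P\in C^\infty(\C)$ with $P(0)=0$ such that $\Omega_P\subset\C^2$ is a smoothly bounded pseudoconvex domain, strongly pseudoconvex off the circle $\{0\}\times\partial\D$, and the functions $F(0,\cdot)$ with $F\in H^\infty(\Omega_P)$ and $\|F\|_\infty\le1$ are uniformly equicontinuous on $\D$. This domain is not Carath\'eodory complete, and it has no proper holomorphic map into a bounded convex domain.
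\end{theorem}

Thus finite type implies Carath\'eodory completeness for $n\le2$ and fails to do so for $n\ge4$. We do not settle the finite-type case in $\C^3$.

The main idea comes from Du's counterexample to bounded $\bar\partial$-solvability~\cite{Du}, which in turn builds on Sibony~\cite{Sibony80}. Du takes a monomial on a singular curve that is not the restriction of a holomorphic function, cuts it off near the singular point, and detects it on circles much larger than the scale of the cutoff. We use the same two scales, but put the missing monomial into the domain instead of into a differential form. Our curve consists of $36$ concurrent lines, and the missing monomial equals $y^{34}$ on one line and zero on the others. On a cone $X$ whose slices $s=\text{const}$ smooth out this curve, $P$ is close to $p(s-y^{34})$ along one end and to $p(s)$ along the other ends, where $p$ is a polynomial of Kohn--Nirenberg type. A residue computation shows that a bounded holomorphic function is then almost independent of the argument of $p$. Its value at $Z=0$ is therefore almost an average over points where $P<0$, and over such points the fibres of $\Omega_P$ extend beyond the unit circle.

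The ordinary cutoff of \cite{Du} would destroy the regularity of the boundary. We replace it by a polynomial in the coordinates and their conjugates. This is possible because such polynomials can interpolate at many more points than holomorphic polynomials of the same degree.

Section~\ref{sec:construction} constructs $P$ and verifies the geometry of the domain. Section~\ref{sec:holder} contains the residue computation and completes the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:two} is proved in Section~\ref{sec:two}. The notation $A\lesssim B$ means $A\le CB$, where $C$ depends only on $n$ and on fixed choices made in the construction, and $A\approx B$ means $A\lesssim B\lesssim A$.

\section{A plurisubharmonic polynomial with a missing monomial}\label{sec:construction}

Write $z=(s,x,y)\in\C^3$, and let $\Lv g(z;V)\coloneqq\sum g_{z_a\bar z_b}(z)V_a\overline{V_b}$ denote the Levi form of a real function $g$. Near the origin, sizes will be measured by
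\[
R=R(z)\coloneqq|s|+|(x,y)|^{34}.
\]
For $|z|\le1$ the function $R$ is Lipschitz, and $|z|^{34}\lesssim R\lesssim|z|$.

Let $t_1,\dots,t_{36}$ be the complex numbers whose real and imaginary parts lie in $\{1,\dots,6\}$. Put
\[
q(t)\coloneqq\prod_{j=1}^{36}(t-t_j),\qquad Q(z)\coloneqq\prod_{j=1}^{36}(x-t_jy)-s^{36},\qquad X\coloneqq\{Q=0\}.
\]
Since the $t_j$ are distinct, $dQ$ vanishes only at the origin. Compactness of the unit sphere and homogeneity give
\begin{equation}\label{eq:cone}
|dQ_z|\approx|z|^{35},\qquad \dist(z,X)\lesssim|Q(z)|\,|z|^{-35}\qquad(z\ne0).
\end{equation}
Fix a small $\tau_0>0$. For $|\tau|<2\tau_0$ the equation $q(t)=\tau^{36}$ has $36$ distinct holomorphic solutions $T_j(\tau)=t_j+O(\tau^{36})$. Hence $X\setminus\{0\}$ is the disjoint union of the \emph{sheets} $X_1,\dots,X_{36}$, parametrized by
\[
\Phi_j(s,y)\coloneqq\bigl(s,\,yT_j(s/y),\,y\bigr),\qquad |s|<\tau_0|y|,
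\]
and the \emph{core} $X_0$, on which $|s|\ge\tau_0|y|$. At each point of $X$ some factor $x-t_jy$ has modulus at most $|s|$, so $|x|\lesssim|y|+|s|$. In particular, $|z|\approx|s|\approx R$ on $X_0\cap\{|z|\le1\}$. Define a function $u$ on $X\setminus\{0\}$ by
\begin{equation}\label{eq:u}
u\coloneqq s-y^{34}\ \text{ on }X_1,\qquad u\coloneqq s\ \text{ on }X_j\quad(j\ne1).
\end{equation}

We shall approximate $p(u)$ on $X$ by a polynomial, where
\[
p(s)\coloneqq|s|^{240}+\frac{14400}{14399}\,|s|^{238}\re s^2.
\]
This variant of the polynomial in \cite{KN} is subharmonic and negative on the imaginary axis:
\begin{equation}\label{eq:p}
p_{s\bar s}=14400\,|s|^{236}\bigl(|s|^2+\re s^2\bigr)\ge0,\qquad p(it)=-\frac{t^{240}}{14399}\quad(t\in\mathbb R).
\end{equation}
Expand $p(s-v)=\sum_{a,b\ge0}p_{ab}(s)v^a\bar v^b$. Each $p_{ab}$ is homogeneous of degree $240-a-b$ in $(s,\bar s)$, and $p_{ab}$ is divisible by $|s|^{236}$ when $a,b\le1$.

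We need two ways of selecting the first sheet. The first is the Lagrange polynomial
\[
\Lambda(t)\coloneqq\prod_{j\ne1}\frac{t-t_j}{t_1-t_j}.
\]
It has degree $35$, so $y^{34a}\Lambda(x/y)$ is a polynomial for $a\ge2$ but not for $a=1$. For the second, put $e_1\coloneqq1$ and $e_j\coloneqq0$ for $2\le j\le36$. Hermite interpolation at six real nodes, applied in each of the variables $\re t$ and $\im t$, gives a real polynomial $B$ of degree at most $17$ in each variable such that
\begin{equation}\label{eq:B}
B(t)=e_j|q(t)|^2+O(|t-t_j|^3)\qquad(t\to t_j,\ 1\le j\le36).
\end{equation}
The total degree of $B$ is at most $34$. Thus $\widetilde B(x,y)\coloneqq|y|^{72}B(x/y)$ is a homogeneous polynomial of degree $72$ in $x,y,\bar x,\bar y$. Set
\[
\chi_{ab}\coloneqq
\begin{cases}
|s|^{-72}\widetilde B(x,y),& a\le1,\ b\le1,\\
\Lambda(x/y),& a\ge2,\\
\overline{\Lambda(x/y)},& a\le1,\ b\ge2,
\end{cases}
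\]
and
\begin{equation}\label{eq:g0}
g_0(z)\coloneqq p(s)+\re\sum_{a+b\ge1}p_{ab}(s)\,y^{34a}\,\bar y^{34b}\,\chi_{ab}.
\end{equation}
All denominators cancel. The term with index $(a,b)$ is a homogeneous polynomial of degree $240+33(a+b)$, so $g_0$ is a real polynomial of degree at most $8160$.

\begin{proposition}\label{prop:g0}
The following estimates hold for $0<|z|\le1$.
\begin{enumerate}
\item All derivatives of $g_0$ of order two or three are $O(R^{167})$.
\item If $z\in X$, then $g_0(z)=p(u)+O(R^{273})$.
\item If $z\in X$ and $V$ is tangent to $X$ at $z$, then $\Lv g_0(z;V)\ge-CR^{271}|V|^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Give $s,\bar s$ weight $1$ and $x,y,\bar x,\bar y$ weight $1/34$, so that a monomial of weight $d$ is $O(R^d)$. The terms of \eqref{eq:g0} containing $\widetilde B$ have weight $240-72+72/34>170$, and the others have weight $240$. A differentiation lowers the weight by at most one. This gives (i).

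On the core, $|z|\approx R$ and $g_0-p(s)$ is a sum of homogeneous polynomials of degree at least $273$. It is therefore $O(R^{273})$, and its second derivatives are $O(R^{271})$. Since $p$ is subharmonic, (ii) and (iii) hold on $X_0$.

Now fix a sheet $X_j$ and put $\tau=s/y$. We claim that $\chi_{ab}\circ\Phi_j-e_j=\psi_{ab}(\tau)$, where the derivatives of $\psi_{ab}$ of order $\nu\le2$ are $O(|\tau|^{36-\nu})$ for $0<|\tau|<\tau_0$. For $\Lambda$ and $\overline\Lambda$ this follows from $\Lambda(t_j)=e_j$ and $T_j(\tau)=t_j+O(\tau^{36})$. In the remaining case, $|q(T_j(\tau))|^2=|\tau|^{72}$ gives
\[
\psi_{ab}(\tau)=|\tau|^{-72}\Bigl(B(T_j(\tau))-e_j|q(T_j(\tau))|^2\Bigr).
\]
By \eqref{eq:B}, the expression in parentheses is real analytic and vanishes to order at least $108$ at $\tau=0$. The claim follows.

Consequently, for $s\ne0$,
\[
E(s,y)\coloneqq g_0(\Phi_j(s,y))-p(s-e_jy^{34})=\re\sum_{a+b\ge1}p_{ab}(s)\,y^{34a}\,\bar y^{34b}\,\psi_{ab}(s/y).
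\]
Each summand is bounded by a constant times
\[
|s|^{240-a-b}|y|^{34(a+b)}|s/y|^{36}\le R^{239}|y|^{34}|s/y|^{36}\lesssim R^{239}|s|^{34}.
\]
Each of up to two differentiations multiplies this bound by $O(|s|^{-1}+|y|^{-1})=O(|s|^{-1})$. Hence $E=O(R^{273})$, and its second derivatives are $O(R^{271})$. These bounds extend to $s=0$ by continuity. The function $p(s-e_jy^{34})$ is plurisubharmonic, and the $(s,y)$-component of a tangent vector $V$ has length at most $|V|$. This proves (ii) and (iii) on $X_j$.
\end{proof}

To absorb the error in (iii) and to control the directions transverse to $X$, put
\begin{equation}\label{eq:g}
U(z)\coloneqq\bigl(|Q|^2+|s|^{242}+|x|^{8228}+|y|^{8228}\bigr)(1+|z|^2),\qquad g\coloneqq g_0+U.
\end{equation}
Here $8228=34\cdot242$, and $g$ has degree $8230$.

\begin{proposition}\label{prop:g}
The polynomial $g$ is plurisubharmonic near the origin, $g(0)=0$, and
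\begin{equation}\label{eq:gonX}
g(z)=p(u)+O(R^{242})\qquad(z\in X,\ 0<|z|\le1).
\end{equation}
\end{proposition}
\begin{proof}
Clearly $g(0)=0$. Since $U\approx R^{242}$ on $X\cap\{|z|\le1\}$, \eqref{eq:gonX} follows from Proposition~\ref{prop:g0}(ii).

Let $z\ne0$ be small and let $|V|=1$. For a holomorphic function $f$, the Levi form of $|f|^2(1+|z|^2)$ equals
\[
|df(V)|^2+|fV+df(V)z|^2\ge\tfrac13\bigl(|df(V)|^2+|f|^2\bigr).
\]
Applying this to $Q$, $s^{121}$, $x^{4114}$ and $y^{4114}$ gives a constant $c>0$ with
\begin{equation}\label{eq:LU}
\Lv U(z;V)\ge c\bigl(|dQ_z(V)|^2+|Q(z)|^2+R^{242}\bigr).
\end{equation}
We claim that
\begin{equation}\label{eq:Lg0}
\Lv g_0(z;V)\ge-CR^{271}-CR^{130}\bigl(|Q(z)|+|dQ_z(V)|\bigr).
\end{equation}
If $|Q(z)|\ge R^{37}$, this follows from Proposition~\ref{prop:g0}(i). Otherwise let $z^*$ be a point of $X$ nearest to $z$. By \eqref{eq:cone} and $R\lesssim|z|$,
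\[
|z-z^*|\lesssim|Q(z)|R^{-35}\le R^2.
\]
So both $R$ and the Euclidean norm are comparable to their values at $z$ along the segment $[z,z^*]$, and in particular $z^*\ne0$. Let $V^*$ be the orthogonal projection of $V$ onto the tangent space of $X$ at $z^*$. Using \eqref{eq:cone} again,
\[
|V-V^*|=\frac{|dQ_{z^*}(V)|}{|dQ_{z^*}|}\lesssim\frac{|dQ_z(V)|+|z|^{34}|z-z^*|}{|z|^{35}}\lesssim R^{-36}\bigl(|dQ_z(V)|+|Q(z)|\bigr).
\]
Proposition~\ref{prop:g0}(i) yields
\[
|\Lv g_0(z;V)-\Lv g_0(z^*;V^*)|\lesssim R^{167}\bigl(|z-z^*|+|V-V^*|\bigr),
\]
and \eqref{eq:Lg0} follows from Proposition~\ref{prop:g0}(iii) at $z^*$.

The last term of \eqref{eq:Lg0} has modulus at most $c(|Q(z)|^2+|dQ_z(V)|^2)+C'R^{260}$. Adding \eqref{eq:LU}, we obtain
\[
\Lv g(z;V)\ge cR^{242}-C'R^{260}-CR^{271}>0
\]
for small $z\ne0$. At the origin the Levi form is nonnegative by continuity.
\end{proof}

Fix $n\ge4$ and let $k\coloneqq\lfloor(n-1)/3\rfloor$. Write $Z\in\C^{n-1}$ as $(z^{(1)},\dots,z^{(k)},Z')$, with $z^{(\nu)}\in\C^3$ and with $Z'$ consisting of the remaining coordinates, if any. For a large constant $A$, define
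\begin{equation}\label{eq:P}
P(Z)\coloneqq S(Z)+A|Z|^{8232},\qquad S(Z)\coloneqq\sum_{\nu=1}^k g(z^{(\nu)}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $\mathcal Ef(Z)\coloneqq\frac{d}{dt}f(tZ)|_{t=1}$. Choose $r_0>0$ so that $S$ is plurisubharmonic, $|S|<1/2$, and $|\mathcal ES|<1$ on a neighborhood of $\{|Z|\le r_0\}$. Since $\deg S<8232$, we can fix $A>0$ so large that $P$ is strictly plurisubharmonic and $\mathcal EP>0$ on $\{|Z|\ge r_0\}$. The function $|Z|^{8232}$ is strictly plurisubharmonic off the origin, so the same is true of $P$.

If $|Z|\le r_0$ and $P(Z)\ge1$, then $A|Z|^{8232}>1/2$, and again $\mathcal EP(Z)>0$. Since $P\to\infty$ at infinity, the set $\{P<1\}$ is bounded and star-shaped, and $dP\ne0$ on $\{P=1\}$. It follows that $\Omega$ is bounded and connected, and that the polynomial $|w|^2+P(Z)-1$ has nonzero gradient on its zero set. This defining function is plurisubharmonic, and strictly so where $Z\ne0$. Finally, a compact smooth real-analytic hypersurface in $\C^n$ contains no germ of a complex curve~\cite{DF} and therefore has finite type~\cite{DAngelo}.
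\end{proof}

\section{H\"older estimates on the central disc}\label{sec:holder}

The next proposition moves evaluation at the origin, with a small error, to a circle on which $g$ is negative. The depth $\eps^{240}$ reached on that circle is much larger than the height $\eps^{241}$ that $g$ is allowed to attain on the way.

\begin{proposition}\label{prop:circle}
There are constants $C,c>0$ with the following property. For every sufficiently small $\eps>0$ there are a compact set $K_\eps\subset\C^3$ containing $0$ and a probability measure $\mu_\eps$ on $K_\eps$ such that:
\begin{enumerate}
\item $g\le C\eps^{241}$ and $|z|^{8228}\le C\eps^{241}$ on $K_\eps$;
\item $g\le-c\eps^{240}$ on the support of $\mu_\eps$;
\item every function $H$ holomorphic near $K_\eps$ satisfies
\[
\Bigl|H(0)-\int H\,d\mu_\eps\Bigr|\le C\eps^{1/300}\sup_{K_\eps}|H|.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
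Define radii $r<L$ by $r\coloneqq\eps^{1/2}$ and $L^{34}\coloneqq\eps^{299/300}$, and put
\[
I\coloneqq\{it:0\le t\le\eps\},\qquad W\coloneqq\{v\in\C:\dist(v,I)\le\eps^3\}.
\]
We have $p\le0$ on $I$ and $|\nabla p|\lesssim\eps^{239}$ on $W$, so $p\le C\eps^{242}$ on $W$. Let
\[
\Psi_j(v,y)\coloneqq\Phi_j(v+e_jy^{34},y)\qquad(v\in W,\ r\le|y|\le L).
\]
These maps are well defined because $|(v+e_jy^{34})/y|\le2\eps^{1/2}+L^{33}<\tau_0$. By \eqref{eq:u}, $u=v$ at the point $\Psi_j(v,y)$. The map
\[
\Psi_1(0,y)=\bigl(y^{34},\,yT_1(y^{33}),\,y\bigr)
\]
extends holomorphically to $|y|\le r$. It sends $0$ to the origin, and $u=0$ at all other points of its image. Let $K_\eps$ be the union of the images of $\Psi_1,\dots,\Psi_{36}$, the disc $\{\Psi_1(0,y):|y|\le r\}$, and the compact set
\[
\{(s,x,y)\in X:s\in I,\ |y|\le r\}.
\]
Let $\mu_\eps$ be the image of normalized arc length on $|y|=r$ under $y\mapsto\Psi_1(i\eps,y)$.

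On $K_\eps\setminus\{0\}$ we have $u\in W$; for the last set this uses $r^{34}=\eps^{17}\le\eps^3$. Moreover $R\lesssim L^{34}$ on $K_\eps$, so
\[
|z|^{8228}\lesssim R^{242}\lesssim\eps^{242\cdot299/300}\le\eps^{241}.
\]
Now (i) follows from \eqref{eq:gonX}. On the support of $\mu_\eps$ we have $u=i\eps$, and (ii) follows from \eqref{eq:gonX} and \eqref{eq:p}.

To prove (iii), assume that $|H|\le1$ on $K_\eps$, and put
\[
G_j(v,y)\coloneqq H(\Psi_j(v,y)),\qquad h(v)\coloneqq\frac1{2\pi i}\int_{|y|=r}G_1(v,y)\,\frac{dy}y.
\]
Then $h(i\eps)=\int H\,d\mu_\eps$, and $h(0)=H(0)$ by the mean value property. Since $I$ has length $\eps$, it suffices to show that
\begin{equation}\label{eq:hprime}
|h'(\sigma)|\lesssim L^{-34}\qquad(\sigma\in I\setminus\{0\}).
\end{equation}

Fix such a $\sigma$. The curve $\{(x,y):Q(\sigma,x,y)=0\}$ is smooth and carries the holomorphic form $\omega=dy/Q_x=-dx/Q_y$. Its compact part $\{|y|\le r\}$ lies in $K_\eps$ and is bounded by $36$ circles, one on each sheet. On the $j$th sheet,
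\[
\omega=b_j(y)\frac{dy}{y^{35}},\qquad b_j(y)\coloneqq\frac1{q'(T_j(\sigma/y))}=\frac1{q'(t_j)}+O(\eps^{18})\qquad(|y|\ge r).
\]
Stokes' theorem gives
\begin{equation}\label{eq:residue}
\sum_{j=1}^{36}\int_{|y|=r}H(\Phi_j(\sigma,y))\,b_j(y)\frac{dy}{y^{35}}=0.
\end{equation}
For $j\ge2$ we have $H(\Phi_j(\sigma,y))=G_j(\sigma,y)$. For $j=1$ and $|y|=r$, Cauchy's estimates on the disc $|v-\sigma|\le\eps^3$ give $|\partial_vG_1(\sigma,y)|\le\eps^{-3}$ and
\[
H(\Phi_1(\sigma,y))=G_1(\sigma-y^{34},y)=G_1(\sigma,y)-y^{34}\partial_vG_1(\sigma,y)+O(\eps^{28}).
\]
We insert this in \eqref{eq:residue}. Since $r^{-34}=\eps^{-17}$, the result is
\begin{equation}\label{eq:twoscales}
\int_{|y|=r}\partial_vG_1(\sigma,y)\,b_1(y)\frac{dy}y=\sum_{j=1}^{36}\int_{|y|=r}G_j(\sigma,y)\,b_j(y)\frac{dy}{y^{35}}+O(\eps^{11}).
\end{equation}
The left side equals $2\pi i\,h'(\sigma)/q'(t_1)+O(\eps^{15})$. On the right, every function $G_j(\sigma,y)b_j(y)$ is holomorphic and $O(1)$ on the whole annulus $r\le|y|\le L$. Moving the contours to $|y|=L$ shows that the sum is $O(L^{-34})$. This proves \eqref{eq:hprime}.
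\end{proof}

An approximation of this kind bounds derivatives in the fibre variable. We state the fact for a general function $P$, because it is needed again in Section~\ref{sec:two}.

\begin{proposition}\label{prop:transfer}
Let $P$ be a continuous real function on $\C^{n-1}$ with $P(0)=0$, and let $\delta,D\in(0,1/2)$. Let $\mu$ be a compactly supported complex measure on $\{P\le-D\}$, with total variation $\|\mu\|$. Suppose that
\[
\Bigl|H(0)-\int H\,d\mu\Bigr|\le\eta\sup_{\{P<\delta\}}|H|
\]
for every bounded holomorphic function $H$ on $\{P<\delta\}$. Then for $F\in H^\infty(\Omega_P)$ and $\ell\ge1$,
\[
|\partial_w^\ell F(0,w)|\le3^\ell\,\ell!\,\bigl(\|\mu\|D^{-\ell}+\eta\,\delta^{-\ell}\bigr)\|F\|_\infty\qquad(|w|^2\le1-2\delta).
\]
\end{proposition}
\begin{proof}
Assume that $\|F\|_\infty\le1$. The function $f(w)\coloneqq\int F(Z,w)\,d\mu(Z)$ is holomorphic and bounded by $\|\mu\|$ on the disc $|w|^2<1+D$. If $|w|^2\le1-\delta$, then $F(\cdot,w)$ is holomorphic on $\{P<\delta\}$, so $|F(0,w)-f(w)|\le\eta$. Apply Cauchy's estimates to $f$ on a disc of radius $D/3$, and to $F(0,\cdot)-f$ on a disc of radius $\delta/3$.
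\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $m_0$ be the unit mass at $0\in\C^3$. On the subspace $\{Z'=0\}$, consider the measure
\[
\mu\coloneqq m_0^{\otimes k}-(m_0-\mu_\eps)^{\otimes k}.
\]
It is a signed sum of $2^k-1$ products of copies of $m_0$ and $\mu_\eps$, and each product has at least one factor $\mu_\eps$. Hence $\|\mu\|\le2^k$. By \eqref{eq:P} and Proposition~\ref{prop:circle}(i) and (ii), there are constants $C_1,c_1>0$ such that, for small $\eps$,
\[
P<\delta\coloneqq C_1\eps^{241}\ \text{ on }K_\eps^k\times\{0\},\qquad P\le-D\coloneqq-c_1\eps^{240}\ \text{ on the support of }\mu.
\]
Let $H$ be bounded and holomorphic on $\{P<\delta\}$. Integrating against $m_0-\mu_\eps$ in one block of variables leaves a holomorphic function of the other blocks. We may therefore apply Proposition~\ref{prop:circle}(iii) $k$ times, which gives
\[
\Bigl|H(0)-\int H\,d\mu\Bigr|\le(C\eps^{1/300})^k\sup_{\{P<\delta\}}|H|.
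\]
Proposition~\ref{prop:transfer} with $\ell=k$ now shows that, for $|w|^2\le1-2\delta$,
\[
|\partial_w^kF(0,w)|\lesssim\bigl(\eps^{-240k}+\eps^{k/300-241k}\bigr)\|F\|_\infty\lesssim\delta^{\alpha_n-k}\|F\|_\infty,
\]
because $\alpha_n=k/(300\cdot241)$. As $\eps$ varies, $\delta$ takes every sufficiently small value. Away from $\partial\D$ the ordinary Cauchy estimates apply, so
\[
|\partial_w^kF(0,w)|\lesssim(1-|w|)^{\alpha_n-k}\|F\|_\infty\qquad(w\in\D).
\]
Let $\beta\in(0,\alpha_n)$ be nonintegral and put $\ell\coloneqq\lfloor\beta\rfloor+1\le k$. Weakening $\alpha_n$ to $\beta$ and integrating along radii gives
\begin{equation}\label{eq:growth}
|\partial_w^\ell F(0,w)|\le C_\beta(1-|w|)^{\beta-\ell}\|F\|_\infty.
\end{equation}
The Hardy--Littlewood theorem \cite[Theorem~5.1]{Duren} states that a holomorphic function on $\D$ whose derivative is $O((1-|w|)^{\theta-1})$, with $0<\theta<1$, is H\"older continuous with exponent $\theta$ on $\overline\D$, with a corresponding bound. Applied to $\partial_w^{\ell-1}F(0,\cdot)$, it yields \eqref{eq:holder}.
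\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Fix $0<\beta<\min\{1,\alpha_n\}$. By \eqref{eq:car} and \eqref{eq:holder},
\[
\tanh c_\Omega\bigl((0,w),(0,w')\bigr)\le C|w-w'|^\beta\qquad(w,w'\in\D).
\]
Thus the points $a_\nu\coloneqq(0,1-1/\nu)$ form a $c_\Omega$-Cauchy sequence with no limit in $\Omega$. By \eqref{eq:growth},
\[
\gamma_\Omega((0,w);\partial/\partial w)\le C_\beta(1-|w|)^{\beta-1},
\]
and the right side is integrable on $[0,1)$. If $\alpha_n>1$, then \eqref{eq:holder} with an exponent greater than one bounds $\partial_wF(0,w)$, and hence $\gamma_\Omega((0,w);\partial/\partial w)$, uniformly in $w$.

Finally, let $\Theta$ be a holomorphic map from $\Omega$ into a bounded convex domain $\Omega'$. Holomorphic maps do not increase the Carath\'eodory distance, so $\Theta(a_\nu)$ is a $c_{\Omega'}$-Cauchy sequence. Since $\Omega'$ is complete, this sequence converges in $\Omega'$. Therefore $\Theta$ is not proper.
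\end{proof}

\section{A smooth counterexample in dimension two}\label{sec:two}

With a one-dimensional base there is no room for the singular curve, and we obtain the measure in Proposition~\ref{prop:transfer} from logarithmic wells instead. Weights with wells of this kind go back to Sibony~\cite{Sibony80}, Berndtsson~\cite{Berndtsson} and Forn\ae ss--Sibony~\cite{FS}. The point here is to space the layers of wells closely enough that every small $\delta$ is covered, while keeping the sum smooth.

Let $b\ge0$ be a smooth radial subharmonic function on $\C$ that vanishes for $|\zeta|\le1/2$, satisfies $\Delta b\ge1$ for $3/4\le|\zeta|\le5/4$, and is harmonic for $|\zeta|\ge2$. Then $b(\zeta)\lesssim\log(2+|\zeta|)$. Let $\chi:\C\to[0,1]$ be smooth, supported in $\{|\zeta|<1/2\}$, and equal to one on $\{|\zeta|\le1/4\}$. For $j\ge2$, put
\[
\theta_j\coloneqq(j!)^{-1/4},\qquad N_j\coloneqq\lceil j^{1/8}\rceil,\qquad v_j(\zeta)\coloneqq\sum_{a^{N_j}=1}\chi\bigl(N_j(\zeta-a)\bigr)\log\bigl(N_j^2|\zeta-a|^2+e^{-2j}\bigr).
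\]
The summands of $v_j$ are nonpositive and have disjoint supports in $\{3/4\le|\zeta|\le5/4\}$. Each is subharmonic where its cutoff equals one, and elsewhere its Laplacian is $O(N_j^2)$. So there is a constant $c_0>0$, independent of $j$, for which
\[
u_j\coloneqq b+c_0N_j^{-2}v_j
\]
is subharmonic. It satisfies $u_j\le b$, it vanishes for $|\zeta|\le1/2$, and $u_j(a)=b(1)-2c_0jN_j^{-2}$ whenever $a^{N_j}=1$. For a large integer $j_0$, define
\begin{equation}\label{eq:Ptwo}
P(z)\coloneqq|z|^2e^{-1/|z|^2}+\sum_{j\ge j_0}\theta_ju_j(4^jz)\qquad(z\in\C).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
On each compact set, the derivatives of order $\ell\ge0$ of $u_j(4^jz)$ are bounded by $C_\ell\,j\,(4^jN_je^j)^\ell$. These bounds are summable against $\theta_j$, so $P$ is smooth. Also $P(0)=0$, and $P$ is subharmonic. The first term of \eqref{eq:Ptwo} makes it strictly subharmonic off the origin. For $|z|\ge1/2$ the function $P$ is radial, has positive radial derivative, and tends to infinity. For $|z|\le1/2$ we have $P<1$ if $j_0$ is large. Hence $\{P<1\}$ is a disc and $dP\ne0$ on its boundary. The geometric assertions follow as in Section~\ref{sec:construction}.

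Let $j$ be large and put $r_j\coloneqq4^{-j}$. On the disc $|z|\le2r_j$, the terms of the series with index less than $j$ vanish. The term with index $\nu\ge j$ is at most $C\theta_\nu(\nu-j+1)$ there, and $|z|^2e^{-1/|z|^2}\lesssim\theta_j$. Since $\theta_{\nu+1}\le2^{-1/4}\theta_\nu$, there are constants $C_2,c_2>0$ such that
\[
P(z)<C_2\theta_j\quad(|z|\le2r_j),\qquad P(r_ja)\le-D_j\coloneqq-c_2j^{3/4}\theta_j\quad(a^{N_j}=1).
\]
Let $\mu_j$ be the uniform probability measure on the points $r_ja$. If $H=\sum_{m\ge0}h_mz^m$ is bounded by one on $|z|\le2r_j$, then
\[
\Bigl|H(0)-\int H\,d\mu_j\Bigr|=\Bigl|\sum_{m\ge1}h_{mN_j}r_j^{mN_j}\Bigr|\le2^{1-N_j}.
\]

Define
\[
\kappa(\delta)\coloneqq\sup\bigl\{\delta^3|\partial_w^3F(0,w)|:\|F\|_\infty\le1,\ |w|^2\le1-2\delta\bigr\}.
\]
For $C_2\theta_j\le\delta\le C_2\theta_{j-1}$, Proposition~\ref{prop:transfer} with $\ell=3$ gives
\[
\kappa(\delta)\lesssim(\delta/D_j)^3+2^{-N_j}\lesssim j^{-3/2},
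\]
because $\theta_{j-1}/\theta_j=j^{1/4}$. This interval has measure $\frac14\log j$ with respect to $d\delta/\delta$, and $\sum j^{-3/2}\log j<\infty$. Thus $\kappa(\delta)/\delta$ is integrable near zero.

Let $\|F\|_\infty\le1$ and $f\coloneqq F(0,\cdot)$. For $\varrho<1$ close to one, put
\[
f_\varrho(w)\coloneqq f(\varrho w)+(1-\varrho)wf'(\varrho w)+\tfrac12(1-\varrho)^2w^2f''(\varrho w).
\]
Taylor's formula for $t\mapsto f(tw)$, together with the definition of $\kappa$ at $\delta=(1-t)/2$, gives
\[
|f(w)-f_\varrho(w)|\le\frac12\int_\varrho^1(1-t)^2|f'''(tw)|\,dt\le4\int_0^{(1-\varrho)/2}\kappa(\delta)\,\frac{d\delta}\delta\qquad(w\in\D).
\]
The right side does not depend on $F$ or $w$ and tends to zero as $\varrho\to1$. For fixed $\varrho$, the functions $f_\varrho$ are uniformly Lipschitz on $\D$ by Cauchy's estimates. Hence the functions $f$ are uniformly equicontinuous.

By \eqref{eq:car}, the points $(0,1-1/\nu)$ form a Cauchy sequence for the Carath\'eodory distance, and they have no limit in $\Omega_P$. The assertion about proper maps follows as in the proof of Theorem~\ref{thm:main}(iii).
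\end{proof}

\end{document}
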